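\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{procedure}{Procedure}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\ii}{\mathbf i}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Cointegration rank in unrestricted high-dimensional VAR($k$)]{Inference on the cointegration rank in unrestricted high-dimensional VAR($k$)}
\author{Claude}
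\date{Autonomous unpublished manuscript}

\begin{abstract}
The paper determines how accurately one can learn the cointegration rank of a Gaussian VAR($k$) when the number of series, $N$, is comparable with the number of periods, $T$. The rank can be anything between $0$ and $N$, and the coefficients need not be sparse or of low rank. For $T/N>2k+1$ we construct a closed-form estimator whose error is of order $(\ln N)^{3/2}$. Its $t$-statistic is asymptotically standard normal, uniformly in the short-run dynamics. This gives confidence intervals for the rank and a test for each value of the rank below $N$. The rate $(\ln N)^{3/2}$ is optimal: no estimator improves on it once the stable roots are allowed to come within a small fixed distance, depending on $T/N$, of one.
\end{abstract}

\maketitle

\section{Introduction}

The cointegration rank of a vector autoregression (VAR) is the number of long-run equilibrium relationships among its coordinates. An error correction analysis starts by determining this number, since all later steps are conditional on it. When the number of series $N$ is fixed, this is done by the likelihood ratio tests of \citet{J88,J91}. When $N$ is not small relative to the number of periods $T$, these tests find far too many relationships.

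\citet{OW18,OW19} explained this failure by letting $N$ and $T$ grow proportionally. In the same regime, \citet{BG1,BG2} constructed tests of the hypothesis of no cointegration for VAR($1$) and VAR($k$), with critical values given by the Airy$_1$ point process. The first-order theory in these papers requires the cointegration rank and the ranks of the short-run coefficient matrices to be $o(N)$. The second-order theory is proved when all these ranks vanish. \citet[Section 6]{BG2} single out the determination of the true rank as the next problem to be solved. They suggest counting the squared sample canonical correlations that exceed the support of the Wachter distribution, and ask when this heuristic is correct.

Other approaches to the rank rely on different assumptions. The theory of \citet{ZRY} and \citet{LS} requires $N$ to be negligible relative to $T$, and that of \citet{FGP} keeps $N$ fixed. \citet{Bai} and \citet{BT} count a bounded number of pervasive trends in a factor model. For a general VAR with $T/N$ bounded, we are not aware of an earlier procedure that is proved to find the rank even with an error $o(N)$.

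We study the problem without low-rank, sparsity, or factor restrictions, assuming Gaussian errors and a uniform version of the usual $I(1)$ condition. There are three results. First, if $T/N$ stays above $2k+1$, then an explicit estimator recovers the rank, which can be as large as $N$, with an error of order $(\ln N)^{3/2}$ (Theorem \ref{Th_upper}). No canonical correlation has to separate from the others for this to hold. Second, the studentized estimator is asymptotically standard normal (Theorem \ref{Th_CLT}). Hence, hypotheses on the rank can be tested in the presence of full-rank short-run dynamics, although the order $N^2$ nuisance parameters are as numerous as the data. Third, the order $(\ln N)^{3/2}$ cannot be improved by any method (Theorem \ref{Th_lower}). In particular, no rule for counting eigenvalues finds the rank in general, even up to a bounded error.

The estimator does not use canonical correlations. It rests on a formula that writes the number of unit roots as a \emph{bilinear} function of the inverse spectral density of the levels and the spectral density of the differences. Neither matrix is estimated accurately when $T/N$ is bounded, but for a bilinear function it suffices to estimate the two without bias on separate parts of the sample. The key step is an exactly unbiased estimator of the inverse spectral density, which remains valid with unit roots. The lower bound comes from hiding many small cointegrated blocks among random walks. The exponent $3/2$ appears when the coupling inside a block is analytically continued to an imaginary value.

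Several tools are borrowed. Unbiasedness comes from the integration by parts of \citet{Stein}, which is also the basis of score matching \citep{Hyv}. Unbiased polynomial statistics were used by \citet{KV} to learn the spectrum of a covariance matrix that cannot itself be estimated. Our lower bound combines the second moment analysis of weak spikes (cf.\ \citet{OMH}) with priors built from polynomial approximation, as in \citet{LNS}, \citet{WY}, and \citet{PW}.

Section \ref{S_setting} introduces the model and the bilinear formula. Section \ref{S_main} constructs the estimator and states the theorems. Section \ref{S_conclusion} concludes. The proofs are collected in Section \ref{S_proofs}.

\section{Setting and a trace formula for the rank}\label{S_setting}

We observe an $N$-dimensional process
\begin{equation}\label{eq_model}
\Delta X_t=\mu+\sum_{i=1}^{k-1}\Gamma_i\Delta X_{t-i}+\Pi X_{t-k}+\eps_t,\qquad t=1,\dots,T,
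\end{equation}
together with its nonrandom initial values $X_{1-k},\dots,X_0$. The errors $\eps_t$ are i.i.d.\ $\mathcal N(0,\Lambda)$ with nondegenerate $\Lambda$, and all parameters are unknown. The object of interest is $r=\rank(\Pi)$. We write $p=N-r$ for the number of common trends.

Let $L$ be the lag operator. Then \eqref{eq_model} reads $A(L)X_t=\mu+\eps_t$, where
$$
A(z)=(1-z)\Bigl(I-\sum_{i=1}^{k-1}\Gamma_iz^i\Bigr)-\Pi z^k=\sum_{i=0}^kA_iz^i .
$$
Every matrix polynomial of degree at most $k$ with $A_0=I$ arises in this way, so $k$ only needs to be an upper bound for the true order. Throughout, $^*$ is transposition (without complex conjugation), $\|\cdot\|$ is the spectral or Euclidean norm, and $\|\cdot\|_F$ is the Frobenius norm.

\begin{definition}\label{Def_class}
For $K\ge1$ and $0<\rho<1$, the class $\mathcal P(K,\rho)$ consists of the models \eqref{eq_model} with the following two properties.
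\begin{enumerate}
\item The function $\Psi(z)=(1-z)A(z)^{-1}$ has no poles in the disc $|z|\le1/\rho$, and in this disc
$$\|\Lambda^{-1/2}A(z)\Lambda^{1/2}\|\le K,\qquad \|\Lambda^{-1/2}\Psi(z)\Lambda^{1/2}\|\le K.$$
\item The vectors $\Lambda^{-1/2}\mu$ and $\Lambda^{-1/2}X_s$, $1-k\le s\le0$, have norms at most $T^K$.
\end{enumerate}
\end{definition}

The first property says that the impulse responses of $\Delta X_t$ decay geometrically. Each fixed model satisfying the $I(1)$ condition of \citet[Chapter 4]{J95} has it for some $K$ and $\rho$. The definition only asks that these constants not deteriorate as $N$ grows. The class is invariant under all invertible linear changes of coordinates, so $\Lambda$ can be arbitrary. The matrices $\Pi$ and $\Gamma_i$ can have any ranks and need not commute.

Define
\begin{equation}\label{eq_Theta_f}
\Theta_l=\sum_{i-j=l}A_i^*\Lambda^{-1}A_j,\quad |l|\le k,\qquad\qquad f(z)=\Psi(z)\Lambda\Psi(1/z)^* .
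\end{equation}
Up to a factor of $2\pi$, $f$ is the spectral density of $\Delta X_t$. For a stationary process the $\Theta_l$ are the inverse autocovariances of \citet{Clev}. Unlike the autocovariances of $X_t$, they stay finite when there are unit roots. We call an array of matrices $\Upsilon=(\Upsilon_l)_{|l|\le k}$ \emph{symmetric} if $\Upsilon_{-l}=\Upsilon_l^*$, and for such arrays we set
\begin{equation}\label{eq_kappa}
\kappa(\Upsilon)=\frac12\sum_{l=-k}^k\tr\Bigl[\Upsilon_l\bigl(l\,f'(1)-l^2f(1)\bigr)\Bigr].
\end{equation}

\begin{proposition}\label{Prop_trace}
For every model in $\mathcal P(K,\rho)$ we have $N-r=\kappa(\Theta)$.
\end{proposition}

For example, a standard scalar random walk has $\Theta_{\pm1}=-1$ and $f\equiv1$, so that $\kappa(\Theta)=1$. In general, the proposition is a form of the argument principle: it computes the multiplicity of the zero of $\det A(z)$ at $z=1$.

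\section{Estimation and testing of the rank}\label{S_main}

\subsection{Estimator}

We estimate $\Theta$ on the first part of the sample and the linear functional $\kappa$ on the second part. There is one tuning parameter, an integer horizon $m$.

\begin{procedure}\label{Proc}
Set $d=(2k+1)N$, $T_1=\lceil (T+d)/2\rceil$, and $n=T_1-k$.

\textbf{Step 1.} Stack the lags and leads, $Z_t=(X_{t-k}^*,\dots,X_{t+k}^*)^*$, $1\le t\le n$. Let $Z$ be the $d\times n$ matrix whose columns are the $Z_t$ minus their average, and set
$$
G=ZZ^*,\qquad W=Z^*G^{-1},\qquad H=I_n-\tfrac1n\mathbf 1\mathbf 1^*-WZ .
$$
Thus, $H$ produces the residuals of a regression on $Z_t$ and a constant.

\textbf{Step 2.} Let $S_l$ be the $n\times n$ matrix with ones in the positions $(t,t-l)$ and zeros elsewhere. Split $d\times d$ matrices into $N\times N$ blocks indexed by $-k,\dots,k$, and define
\begin{equation}\label{eq_Theta_hat}
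\tilde\Theta_j=\sum_{l=-k}^k\Bigl[\tr(HS_l)\,G^{-1}-W^*S_lW\Bigr]_{l,j},\qquad
\hat\Theta_j=\tfrac12\bigl(\tilde\Theta_j+\tilde\Theta_{-j}^*\bigr).
\end{equation}

\textbf{Step 3.} Form the long second differences $D_t=X_{t+m}-2X_t+X_{t-m}$ and the scalars
\begin{equation}\label{eq_y}
y_t=\frac12\sum_{l=-k}^k l\,D_{t+m}^*\hat\Theta_lD_{t+l}.
\end{equation}

\textbf{Step 4.} Set $b=\lceil T^{1/2}\rceil$ and $g=2m+k+\lceil T^{1/4}\rceil$. Place $M=\lfloor (T-T_1)/(b+2g)\rfloor$ consecutive windows of length $b+2g$ in $\{T_1+1,\dots,T\}$. Let $q_i$ be $N$ plus the average of $y_t$ over the $b$ central dates of the $i$th window. The estimator and its standard error are given by
$$
\hat r=\frac1M\sum_{i=1}^Mq_i,\qquad \hat s^2=\frac1{M(M-1)}\sum_{i=1}^M(q_i-\hat r)^2 .
$$
\end{procedure}

The last step is the familiar studentization by batch means, cf.\ \citet{IM}. A change of coordinates $X_t\mapsto RX_t$ replaces $\hat\Theta_l$ by $(R^*)^{-1}\hat\Theta_lR^{-1}$, and $\Theta_l$ changes in the same way. Therefore, $\hat r$ and $\hat s$ do not depend on the coordinates.

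\subsection{Asymptotics}

Fix $k$, $K$, $\rho$, and $\delta>0$. We assume that
\begin{equation}\label{eq_regime}
T\ge(2k+1+\delta)N,\qquad \frac{2\ln T}{\ln(1/\rho)}\le m\le(\ln T)^2 .
\end{equation}
In the next three statements the constants $C$ and $T_0$ depend only on $k,K,\rho,\delta$. The first statement explains the role of Step 2.

\begin{proposition}\label{Prop_unbiased}
Assume \eqref{eq_regime} and $T\ge T_0$. For every model in $\mathcal P(K,\rho)$ we have $\E\hat\Theta_l=\Theta_l$. In coordinates in which $\Lambda=I$, for all nonrandom $N\times N$ matrices $E_l$,
$$
\E\max_l\|\hat\Theta_l\|^6\le C,\qquad \Var\Bigl(\sum_l\tr(\hat\Theta_lE_l^*)\Bigr)\le\frac CT\sum_l\|E_l\|_F^2 .
$$
\end{proposition}

Formally setting $k=0$ turns \eqref{eq_Theta_hat} into $(n-N-2)G^{-1}$, the classical unbiased estimator of a precision matrix from i.i.d.\ data.

\begin{theorem}\label{Th_upper}
Assume \eqref{eq_regime} and $T\ge T_0$. For every model in $\mathcal P(K,\rho)$,
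$$
\E(\hat r-r)^2+\E\hat s^2\le C\,\frac NT\,m^3 .
$$
\end{theorem}

With the smallest admissible $m$, the error is $O\bigl(\sqrt{N/T}\,(\ln T)^{3/2}\bigr)$. This choice uses a bound on $\rho$. If no bound is available, then $m=\lceil\ln T\cdot\ln\ln T\rceil$ is eventually admissible for every $\rho$. When $Nm^3/T\to0$, rounding $\hat r$ gives the exact rank with probability tending to one.

\begin{theorem}\label{Th_CLT}
Let $T\to\infty$. Uniformly over $N$ and $m$ satisfying \eqref{eq_regime}, over the models in $\mathcal P(K,\rho)$ with $r<N$, and over $x\in\mathbb R$,
$$
\Prob\Bigl(\frac{\hat r-r}{\hat s}\le x\Bigr)\longrightarrow\frac1{\sqrt{2\pi}}\int_{-\infty}^xe^{-u^2/2}\,du .
$$
\end{theorem}

Let $z_\alpha$ be the upper $\alpha$ quantile of the standard normal law. For nonstationary models, $\hat r\pm z_{\alpha/2}\hat s$ is a confidence interval for $r$ with asymptotic coverage $1-\alpha$. To test the hypothesis $r\le r_0$ for any $r_0<N$, reject when $\hat r>r_0+z_\alpha\hat s$. The rejection probability tends to $\alpha$ if $r=r_0$ and is asymptotically at most $\alpha$ if $r<r_0$. By Theorem \ref{Th_upper}, it tends to one if $(r-r_0)/\sqrt{Nm^3/T}\to\infty$.

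\subsection{Optimality}

One might suspect that the factor $m^3$ is a defect of our procedure. The next theorem shows that it belongs to the problem.

\begin{theorem}\label{Th_lower}
For each $\tau>0$ there exist $\rho_0<1$, $c>0$, and $N_0$ with the following property. Let $k\ge1$, $K\ge20$, $\rho_0\le\rho<1$, $N\ge N_0$, and $T\le\tau N$. For every estimator $\tilde r$ there is a model in $\mathcal P(K,\rho)$ under which
$$
\Prob\bigl(|\tilde r-r|>c\,(\ln N)^{3/2}\bigr)>\tfrac12 .
$$
The model can be taken to be a VAR($1$) with $\Lambda=I$, $\mu=0$, and zero initial values.
\end{theorem}

The number $\rho_0$ does not depend on $N$, so the difficulty is not caused by roots that are local to unity. Applying the theorem to the midpoint of a confidence interval shows that the length of our interval also has the optimal order. Theorems \ref{Th_upper} and \ref{Th_lower} together identify the minimax rate.

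\begin{corollary}\label{Cor_minimax}
Fix $k$, $\delta$, $\tau$, $K\ge20$, and $\rho\in[\rho_0(\tau),1)$. There are $c,C>0$ such that for all large $N$ and $2k+1+\delta\le T/N\le\tau$,
$$
c\,(\ln N)^3\le\inf_{\tilde r}\ \sup_{\mathcal P(K,\rho)}\E(\tilde r-r)^2\le C\,(\ln N)^3 .
$$
\end{corollary}

\begin{remark}
Our test does not replace that of \citet{BG2} in the setting for which the latter was designed. One strong cointegrating relationship can produce an outlying canonical correlation, while it shifts the mean of $\hat r$ by only one. The advantage of $\hat r$ is that it counts strong and weak relationships alike, and that its distribution theory allows for general short-run dynamics.
\end{remark}

\section{Conclusion}\label{S_conclusion}

When $N$ and $T$ are comparable, the cointegration rank of an unrestricted VAR cannot in general be found exactly. It can be found up to an error of order $(\ln N)^{3/2}$, this order is the best possible, and inference requires only normal critical values.

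Two restrictions remain. Our estimator needs $T>(2k+1)N$, whereas the likelihood ratio statistic exists for $T>(k+1)N$, and we do not know the optimal rate in between. The proof of Proposition \ref{Prop_unbiased} uses Gaussianity in an essential way, and other error distributions are not covered. In addition, the results are asymptotic: we have not optimized the constants or studied the finite sample performance of the procedure.

\section{Appendix: Proofs}\label{S_proofs}

Section \ref{S_residue} proves Proposition \ref{Prop_trace} through a residue computation. Section \ref{S_Stein} proves Proposition \ref{Prop_unbiased}. Section \ref{S_windows} combines the two and establishes Theorems \ref{Th_upper} and \ref{Th_CLT}. Sections \ref{S_block}--\ref{S_hybrid} contain the proof of Theorem \ref{Th_lower} and can be read separately.

We write $\oint$ for the average over the unit circle and $[z^j]$ for a Laurent coefficient. In Sections \ref{S_residue}--\ref{S_windows} we change coordinates so that $\Lambda=I$. There, $T$ is large, and the positive constants $c,C$ depend only on $k,K,\rho,\delta$. A quantity is called \emph{negligible} if it is $O(\exp(-cT^{1/4}))$.

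\subsection{The trace formula}\label{S_residue}

Evaluating $A\Psi=\Psi A=(1-z)I$ and its derivative at $z=1$, we get
\begin{equation}\label{eq_at_one}
A(1)\Psi(1)=\Psi(1)A(1)=0,\qquad A'(1)\Psi(1)+A(1)\Psi'(1)=-I .
\end{equation}
Since $A(1)=-\Pi$, the first identity gives $\rank\Psi(1)\le p$, and the second gives $\rank\Psi(1)\ge p$. Multiplying the second identity by $\Psi(1)$ yields $\Psi(1)A'(1)\Psi(1)=-\Psi(1)$. Hence, $-A'(1)\Psi(1)$ is an idempotent of rank $p$, and
\begin{equation}\label{eq_idempotent}
-\tr\bigl(A'(1)\Psi(1)\bigr)=p .
\end{equation}
Further, $f(1)=\Psi(1)\Psi(1)^*$ and $f'(1)=\Psi'(1)\Psi(1)^*-\Psi(1)\Psi'(1)^*$, so that
\begin{equation}\label{eq_f_Frob}
\|f(1)\|_F^2+\|f'(1)\|_F^2\le Cp,\qquad |\kappa(\Upsilon)|\le Cp\max_l\|\Upsilon_l\| .
\end{equation}

For a symmetric array $\Upsilon$ and an orthogonal projector $P$, define
$$
\Xi(z)=\sum_ll\,\Upsilon_lz^{-l},\qquad F(z)=\bigl(A(1/z)^*\bigr)^{-1}\Xi(z)A(z)^{-1},\qquad \xi_P(z)=\tr\bigl(PF(z)\bigr).
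$$

\begin{lemma}\label{L_residue}
Suppose that $\max_l\|\Upsilon_l\|\le\Omega$ and $\Psi(1)P=\Psi(1)$. Then $\xi_P(1/z)=-\xi_P(z)$, and in the annulus $\rho\le|z|\le1/\rho$,
$$
\xi_P(z)=\kappa(\Upsilon)\,\frac{1+z}{1-z}+\sum_{j\in\mathbb Z}a_jz^j,\qquad |a_j|\le C\,\Omega\,\rank(P)\,\rho^{|j|}.
$$
\end{lemma}

\begin{proof}
The symmetry of $\Upsilon$ gives $\Xi(1/z)^*=-\Xi(z)$. Thus, $F(1/z)^*=-F(z)$ and $\xi_P(1/z)=-\xi_P(z)$. The only possible singularity of $\xi_P$ in the annulus is a pole of order at most two at $z=1$. Since $\xi_P$ is an odd function of $\ln z$, the pole is at most simple.

The function $A(z)^{-1}(I-P)=\Psi(z)(I-P)/(1-z)$ is regular at $z=1$. Hence, so is $\xi_I-\xi_P=\tr\bigl((I-P)F(I-P)\bigr)$, and it suffices to find the residue for $P=I$. We have
$$
\xi_I(z)=-\frac{z\tr\bigl(\Xi(z)f(z)\bigr)}{(1-z)^2}.
$$
The trace in the numerator vanishes at $z=1$, because the pole is at most simple. By \eqref{eq_kappa}, its derivative there is $2\kappa(\Upsilon)$. So $\xi_I(z)=2\kappa(\Upsilon)/(1-z)+O(1)$.

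It follows that $\xi_P(z)-\kappa(\Upsilon)\frac{1+z}{1-z}$ is analytic in the annulus. On the boundary circles it is $O(\Omega\rank P)$, by Definition \ref{Def_class}, \eqref{eq_f_Frob}, and $\rank P\ge p$. Cauchy's estimates finish the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop_trace}]
Take $\Upsilon=\Theta$. Since $\sum_l\Theta_lz^{-l}=A(1/z)^*A(z)$, we have $\Xi(z)=-z\frac{d}{dz}\bigl(A(1/z)^*A(z)\bigr)$. Therefore, $\xi_I(z)=\eta(z)-\eta(1/z)$ with $\eta(z)=-z\tr\bigl(A'(z)A(z)^{-1}\bigr)$. By \eqref{eq_idempotent}, $\eta(z)=p/(1-z)+O(1)$ near $z=1$. Thus, $\xi_I(z)=2p/(1-z)+O(1)$, and Lemma \ref{L_residue} gives $\kappa(\Theta)=p$.
\end{proof}

\subsection{Unbiased estimation of the inverse spectral density}\label{S_Stein}

Let $\mathbf x=(X_1,\dots,X_{T_1})$ and $\boldsymbol\eps=(\eps_1,\dots,\eps_{T_1})$. Then $\mathbf A(\mathbf x-\E\mathbf x)=\boldsymbol\eps$, where $\mathbf A$ is the lower triangular block Toeplitz matrix with symbol $A(z)$. In particular, $\|\mathbf A\|\le K$ and $\Cov(\mathbf x)\ge K^{-2}I$.

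The means satisfy $\sum_{t\ge1}\E X_tz^t=A(z)^{-1}\bigl(\mu z/(1-z)+v(z)\bigr)$, where $v$ is a polynomial of degree at most $k$ determined by the initial values. After multiplication by $(1-z)^2$, this function is analytic and $O(T^K)$ for $|z|\le1/\rho$. Hence,
\begin{equation}\label{eq_mean}
\|\E\Delta^2X_t\|\le CT^K\rho^t,\qquad t\ge3 .
\end{equation}

\begin{lemma}\label{L_inverse}
We have $\E\|G^{-1}\|^6\le CT^{-6}$.
\end{lemma}

\begin{proof}
We use a net argument of the kind employed for rectangular random matrices by \citet{LPRT}. Let $n'=n-\lceil\sqrt T\rceil$, and let $Y$ be the $d\times n'$ matrix with columns $\Delta^2Z_t$, $n-n'<t\le n$. By \eqref{eq_regime}, $n'\ge T/3$ and $n'-d\ge2\gamma T$ for a constant $\gamma>0$. Second differencing annihilates constants and has norm at most $4$. Therefore, $a^*Ga\ge\|Y^*a\|^2/16$ for all $a\in\mathbb R^d$.

\textbf{Step 1.} By \eqref{eq_mean}, $\|\E Y\|\le1$. The covariance matrix of the sequence $(\Delta^2X_t)$ has norm at most $\sup_{|z|=1}\|(1-z)\Psi(z)\|^2\le4K^2$. So $\Var(a^*Yv)\le C$ for unit vectors $a$ and $v$. A union bound over $\frac14$-nets of the two spheres gives
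$$
\Prob\bigl(\|Y\|>x\sqrt T\bigr)\le e^{-cx^2T},\qquad x\ge C .
$$

\textbf{Step 2.} Fix a unit vector $a=(a_{-k},\dots,a_k)$ and put $a(z)=\sum_la_lz^l$. Since $\Cov(\mathbf x)\ge K^{-2}I$, we can represent $\mathbf x$ as the sum of a white noise of variance $K^{-2}$ and an independent Gaussian vector. Conditionally on the latter, $Y^*a$ is Gaussian, and its covariance matrix is Toeplitz with symbol $\varphi(z)=K^{-2}|1-z|^4\|a(z)\|^2$. By Szeg\H o's inequality \citep{GS}, its determinant is at least $\exp(n'\oint\ln\varphi)$.

Let $e$ be the unit vector in the direction of the largest $a_l$. Then $z^ke^*a(z)$ is a scalar polynomial of degree at most $2k$ with a coefficient of size at least $(2k+1)^{-1/2}$. By the formulas of Jensen and Vieta, every coefficient of a polynomial $\pi$ of degree at most $2k$ is bounded by $4^k\exp(\oint\ln|\pi|)$. Since $\oint\ln|1-z|=0$, we get $\oint\ln\varphi\ge-C$. The density of $Y^*a$ is thus at most $C^{n'}$, and the formula for the volume of a ball gives
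$$
\Prob\bigl(\|Y^*a\|\le2\epsilon\sqrt T\bigr)\le(C\epsilon)^{n'},\qquad\epsilon>0 .
$$

\textbf{Step 3.} Take $x=\epsilon^{-\gamma}$ and an $(\epsilon/x)$-net of the unit sphere of $\mathbb R^d$. For all $\epsilon$ below a constant,
$$
\Prob\Bigl(\min_{\|a\|=1}\|Y^*a\|\le\epsilon\sqrt T\Bigr)\le\Bigl(\frac{3x}\epsilon\Bigr)^d(C\epsilon)^{n'}+e^{-cx^2T}\le C^T\epsilon^{\gamma T}+\epsilon^T\le\epsilon^{cT}.
$$
Integrating this tail bound proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop_unbiased}]
Set $\mathbf u=\mathbf A^*\boldsymbol\eps$. For a smooth vector field $V(\mathbf x)$ that grows at most polynomially together with its Jacobian matrix $\nabla V$,
\begin{equation}\label{eq_Stein}
\E\bigl(\langle\mathbf u,V\rangle-\dv V\bigr)=0,\qquad
\E\bigl(\langle\mathbf u,V\rangle-\dv V\bigr)^2=\E\|\mathbf AV\|^2+\E\tr\bigl((\nabla V)^2\bigr).
\end{equation}
These are the first and second order Stein identities \citep{Stein,BZ}, applied to $\mathbf AV$ as a function of the standard Gaussian vector $\boldsymbol\eps$.

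View $\Theta$, $\tilde\Theta$, and $E=(E_{-k},\dots,E_k)$ as $N\times d$ matrices. Let the components of $V$ at the dates $1,\dots,n$ be the columns of $EW^*$, and let the remaining components be zero. For $t\le n$,
$$
u_t=\sum_{i=0}^kA_i^*\eps_{t+i}=\Theta Z_t-A(1)^*\mu .
$$
Since $\mathbf 1^*W=0$ and $ZW=I$, we conclude that $\langle\mathbf u,V\rangle=\tr(\Theta E^*)$ is not random.

If the matrix with columns $Z_t$ receives an increment $\dot Z$, then to the first order $W$ receives the increment
\begin{equation}\label{eq_dW}
\dot W=H\dot Z^*G^{-1}-W\dot ZW .
\end{equation}
The $a$th coordinate $X_t^a$ of $X_t$ occupies the row $(l,a)$ of the column $t-l$, for each $l$ such that this column exists. Hence, for any column index $\iota$ of $W$,
$$
\sum_{t=1}^n\frac{\partial W_{t,\iota}}{\partial X_t^a}=\sum_l\sum_t\Bigl(H_{t,t-l}\,(G^{-1})_{(l,a),\iota}-W_{t,(l,a)}W_{t-l,\iota}\Bigr)=\tilde\Theta_{a,\iota}.
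$$
In other words, $\dv V=\tr(\tilde\Theta E^*)$.

Next, $\|W\|^2=\|G^{-1}\|$, so $\|V\|^2\le\|E\|_F^2\|G^{-1}\|$. A linear map $\dot Z\mapsto Q_1\dot ZQ_2$ has Hilbert--Schmidt norm $\|Q_1\|_F\|Q_2\|_F$, and the map from increments of $\mathbf x$ to $\dot Z$ has norm at most $\sqrt{2k+1}$. Thus, \eqref{eq_dW} implies
$$
\tr\bigl((\nabla V)^2\bigr)\le\|\nabla V\|_F^2\le CT\|E\|_F^2\|G^{-1}\|^2 .
$$

The field $V$ is singular on the null set $\{\det G=0\}$. To justify \eqref{eq_Stein}, replace $G^{-1}$ by $(G+\epsilon I)^{-1}$ throughout. The field becomes smooth, \eqref{eq_dW} and the above bounds in terms of $\|G^{-1}\|$ continue to hold, and $\langle\mathbf u,V\rangle=\tr\bigl(\Theta G(G+\epsilon I)^{-1}E^*\bigr)$ is bounded. By Lemma \ref{L_inverse}, dominated convergence applies as $\epsilon\to0$. We obtain
$$
\E\tr(\tilde\Theta E^*)=\tr(\Theta E^*),\qquad\Var\tr(\tilde\Theta E^*)\le C\|E\|_F^2/T .
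$$
Symmetrization is an orthogonal projection that fixes $\Theta$, so the same holds for $\hat\Theta$. Finally, \eqref{eq_Theta_hat} gives $\|\hat\Theta_l\|\le(2k+1)(n+1)\|G^{-1}\|$, and Lemma \ref{L_inverse} bounds the sixth moment.
\end{proof}

\subsection{Averaging over windows}\label{S_windows}

Set
$$
\omega(z)=z^m-2+z^{-m},\qquad\beta(z)=\omega(z)A(z)^{-1}=z^{-m}(1-z^m)(1+z+\dots+z^{m-1})\Psi(z).
$$
The coefficients $\beta_j$ of $\beta$ vanish for $j<-m$ and satisfy $\|\beta_j\|\le C\min(1,\rho^{j-m})$. At the dates used in Procedure \ref{Proc} we have $D_t=\E D_t+\sum_{s\ge1}\beta_{t-s}\eps_s$. The mean $\E D_t$ is negligible by \eqref{eq_mean}, because $D_t=(1+L+\dots+L^{m-1})^2\Delta^2X_{t+m}$.

For a symmetric array $\Upsilon$, define $q_i^\bullet(\Upsilon)$ in the same way as $q_i$, with $\Upsilon$ in place of $\hat\Theta$ and with $D_t$ replaced by the sum of $\beta_{t-s}\eps_s$ over $s$ in the $i$th window. The random functions $q_i^\bullet(\cdot)$ are i.i.d.\ and independent of $\hat\Theta$. By the choice of $g$, the replacement changes each $D_t$ by an amount with negligible $L^6$ norm. H\"older's inequality and Proposition \ref{Prop_unbiased} show that
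\begin{equation}\label{eq_coupling}
\E\bigl(q_i-q_i^\bullet(\hat\Theta)\bigr)^2\quad\text{is negligible.}
\end{equation}

\begin{lemma}\label{L_window}
Let $\Upsilon$ be a nonrandom symmetric array with $\max_l\|\Upsilon_l\|\le\Omega$. Then
\begin{enumerate}
\item[(a)] $|\E q_1^\bullet(\Upsilon)-N+\kappa(\Upsilon)|\le C\Omega/T$;
\item[(b)] $\Var q_1^\bullet(\Upsilon)\le C\Omega^2Nm^3/b$;
\item[(c)] $\Var q_1^\bullet(\Upsilon)\ge c\,pm/b$, provided that $p\ge1$, $\kappa(\Upsilon)\ge p/2$, and $\Omega\le m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend $(\eps_s)$ to a two-sided i.i.d.\ sequence and set $D_t^\circ=\beta(L)\eps_t$. Define $y_t^\circ$ and $q^\circ$ from $D^\circ$ and $\Upsilon$ as in Procedure \ref{Proc}, using the first window. The $L^2$ norm of $q^\circ-q_1^\bullet(\Upsilon)$ is $\Omega$ times a negligible quantity, so it suffices to prove the bounds for $q^\circ$.

We have $y_t^\circ=\frac12\bigl(L^{-m}\beta(L)\eps_t\bigr)^*\bigl(\Xi(L)\beta(L)\eps_t\bigr)$. If we sum these quadratic forms over all $t\in\mathbb Z$, then the matrix standing between $\eps_s^*$ and $\eps_{s-j}$ is $\frac12[z^j]\bigl(z^m\omega(z)^2F(z)\bigr)$. Introduce
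$$
\zeta(z)=(z^m-z^{-m})\,\omega(z)^2=z^{3m}-4z^{2m}+5z^m-5z^{-m}+4z^{-2m}-z^{-3m}.
$$
Using $\xi_P(1/z)=-\xi_P(z)$, we obtain for $j\ge1$
\begin{equation}\label{eq_mean_cov}
\E y_t^\circ=\tfrac14[z^0](\zeta\xi_I),\qquad\sum_{t\in\mathbb Z}\Cov\bigl(y_t^\circ,\ \eps_s^*P\eps_{s-j}\bigr)=\tfrac12[z^j](\zeta\xi_P).
\end{equation}
Since $\zeta(1)=0$, the product $\zeta(z)\frac{1+z}{1-z}$ is a Laurent polynomial. Its $j$th coefficient is $\sum_i\operatorname{sign}(j-i)\,[z^i]\zeta$, which equals $-4$ for $|j|<m$. By Lemma \ref{L_residue}, whenever $\Psi(1)P=\Psi(1)$,
\begin{equation}\label{eq_plateau}
[z^j](\zeta\xi_P)=-4\kappa(\Upsilon)+O\bigl(\Omega\rank(P)\rho^{m-|j|}\bigr),\qquad|j|<m .
\end{equation}
Taking $P=I$ and $j=0$, and recalling that $\rho^m\le T^{-2}$, we get (a).

For (b), let $\mathcal R_j=\E D_{t+j}^\circ(D_t^\circ)^*$. By Parseval's identity,
$$
\sum_j\|\mathcal R_j\|_F^2\le N\oint\|\beta\|^4\le CN\oint|1+z+\dots+z^{m-1}|^4\le CNm^3 .
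$$
By Wick's formula, the autocovariance at lag $j$ of the sequence $(D^\circ_{t+m})^*\Upsilon_lD^\circ_{t+l}$ is at most $\Omega^2\bigl(\|\mathcal R_j\|_F^2+\|\mathcal R_{j+m-l}\|_F\|\mathcal R_{j-m+l}\|_F\bigr)$ in absolute value. Summing over $j$ and using the Cauchy--Schwarz inequality gives (b).

For (c), let $P$ be the projector on the row space of $\Psi(1)$, so that $\rank P=p$. The variables $p^{-1/2}\eps_s^*P\eps_{s-j}$, $s\in\mathbb Z$, $j\ge1$, are centered and orthonormal. Take $1\le j\le m/2$ and $s$ in the middle third of the $b$ central dates. In \eqref{eq_mean_cov}, the dates $t$ that are not central contribute $\Omega$ times a negligible quantity, by the decay of the coefficients of $\beta$. Hence, \eqref{eq_plateau} yields
$$
b\,\Cov\bigl(q^\circ,\ \eps_s^*P\eps_{s-j}\bigr)=-2\kappa(\Upsilon)+O\bigl(mp\rho^{m/2}\bigr)\le-p/2 .
$$
There are at least $cbm$ such pairs $(s,j)$. Bessel's inequality gives $\Var q^\circ\ge cbm\cdot p/(4b^2)$, which is (c).
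\end{proof}

\begin{proof}[Proof of Theorems \ref{Th_upper} and \ref{Th_CLT}]
By \eqref{eq_coupling}, replacing $q_i$ with $q_i^\bullet(\hat\Theta)$ changes $\hat r$ and $\hat s$ by negligible amounts in $L^2$. We make this replacement. Conditionally on $\hat\Theta$, the $q_i$ are now i.i.d., with some mean $e$ and variance $\sigma^2$. By Proposition \ref{Prop_trace},
\begin{equation}\label{eq_decomposition}
\hat r-r=(\hat r-e)+\bigl(e-N+\kappa(\hat\Theta)\bigr)+\bigl(\kappa(\Theta)-\kappa(\hat\Theta)\bigr).
\end{equation}
Note that $Mb\ge cT$. Apply Lemma \ref{L_window} with $\Omega=\max_l\|\hat\Theta_l\|$, Proposition \ref{Prop_unbiased}, and \eqref{eq_f_Frob}. The second moments of the three terms in \eqref{eq_decomposition} are at most $CNm^3/T$, $C/T^2$, and $Cp/T$, respectively. Also $\E\hat s^2=\E\sigma^2/M\le CNm^3/T$. This proves Theorem \ref{Th_upper}.

Now let $p\ge1$. With probability tending to one, $\kappa(\hat\Theta)\ge p/2$ and $\Omega\le m$. On this event $\sigma/\sqrt M\ge c\sqrt{pm/T}$, by Lemma \ref{L_window}(c). Since $m\to\infty$, the last two terms of \eqref{eq_decomposition} and the errors of the replacement are $o(\sigma/\sqrt M)$ in probability.

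Conditionally on $\hat\Theta$, each $q_i-e$ is a centered Gaussian quadratic form, so its fourth moment is at most $15\sigma^4$. By the Berry--Esseen theorem, the conditional distribution function of $\sqrt M(\hat r-e)/\sigma$ is within $C/\sqrt M$ of the standard normal one. By Chebyshev's inequality, $M\hat s^2/\sigma^2\to1$ in probability. All the bounds are uniform and $M\to\infty$, so Theorem \ref{Th_CLT} follows.
\end{proof}

\subsection{A two-dimensional block}\label{S_block}

We turn to Theorem \ref{Th_lower}. Fix $h\in(0,1/100]$, which will be chosen small depending on $\tau$, and set $\rho_0=1-h/2$. From now on constants can depend on $\tau$ and $h$, unless they are called absolute. For a parameter $\theta=(w,\gamma)$, put $\lambda_0=1-h$ and $\lambda=1-h+hw$, and define
$$
a_\theta(z)=\begin{pmatrix}1-\lambda_0z&0\\-\gamma hz&1-\lambda z\end{pmatrix}.
$$
We call $\theta$ \emph{admissible} if $w\in[0,\frac18]\cup\{1\}$ and $\gamma\in[0,\frac18]$. The VAR($1$) with polynomial $a_\theta$ has cointegration rank $r(\theta)=2$ if $w\ne1$ and $r(\theta)=1$ if $w=1$. With
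$$
\phi_\lambda(z)=\frac{1-z}{1-\lambda z}=1-\frac{(1-\lambda)z}{1-\lambda z},\qquad\chi(z)=\frac{hz}{1-\lambda_0z}=1-\phi_{\lambda_0}(z),
$$
we have
$$
\psi_\theta(z):=(1-z)a_\theta(z)^{-1}=\begin{pmatrix}1&0\\0&\phi_\lambda\end{pmatrix}\begin{pmatrix}\phi_{\lambda_0}&0\\\gamma\chi&1\end{pmatrix}.
$$
Let $\theta$ be admissible. On the unit circle $|\phi_\lambda|,|\phi_{\lambda_0}|\le1.01$ and $|\chi|\le1$. In the disc $|z|\le1/\rho_0$ we have $|1-\phi_\lambda|,|\chi|\le8/3$. Hence,
\begin{equation}\label{eq_psi_bounds}
\sup_{|z|=1}\|\psi_\theta\|<\sqrt2,\qquad\sup_{|z|\le1/\rho_0}\max(\|\psi_\theta\|,\|a_\theta\|)\le20 .
\end{equation}

Define $B_\theta(z)=\psi_\theta(z)\psi_\theta(1/z)^*-I_2$. We regard it as an element of the Hilbert space of $2\times2$ matrix functions on the circle with the norm $\|B\|_2^2=\oint\|B\|_F^2$. The definition makes sense for complex parameters, and the value $\gamma=\ii=\sqrt{-1}$ is special.

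\begin{lemma}\label{L_block}
Let $|\gamma|<4$, and let $|w|<1$ or $w=1$. Then $B_\theta$ is holomorphic in $\gamma$ and in $|w|<1$, and $\|B_\theta\|_2\le C_0\sqrt h$ with an absolute constant $C_0$. Moreover, there is a function $\dot B$ with $\|\dot B\|_2\le C$ such that
\begin{equation}\label{eq_smooth}
\bigl\|B_{(w,\ii)}-B_{(1,\ii)}-(1-w)\dot B\bigr\|_2\le C\min\Bigl(|1-w|,\ \frac{|1-w|^2}{\sqrt{1-|w|}}\Bigr),\qquad|w|<1 .
\end{equation}
\end{lemma}

\begin{proof}
Write $\check\phi(z)=\phi(1/z)$. The entries of $B_\theta$ are
$$
B_{11}=\phi_{\lambda_0}\check\phi_{\lambda_0}-1,\qquad B_{21}=\check B_{12}=\gamma\chi\phi_\lambda\check\phi_{\lambda_0},\qquad B_{22}=\phi_\lambda\check\phi_\lambda(1+\gamma^2\chi\check\chi)-1 ,
$$
and holomorphy is clear. Let $|w|<1$ and $\sigma=1-\lambda=h(1-w)$. Since $2\operatorname{Re}(1-w)\ge|1-w|^2$, we have
\begin{equation}\label{eq_disc}
1-|\lambda|^2\ge\frac{|\sigma|^2}{2h},\qquad\text{and also}\qquad1-|\lambda|^2\ge h(1-|w|).
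\end{equation}
The Fourier coefficients of $1/((1-\lambda z)(1-\lambda/z))$ are $\lambda^{|j|}/(1-\lambda^2)$. Thus,
\begin{equation}\label{eq_norms}
\Bigl\|\frac1{1-\lambda z}\Bigr\|_2=\frac1{\sqrt{1-|\lambda|^2}},\qquad\Bigl\|\frac\sigma{(1-\lambda z)(1-\lambda/z)}\Bigr\|_2\le\frac{\sqrt2}{\sqrt{1-|\lambda|^2}} .
\end{equation}
By \eqref{eq_disc} and \eqref{eq_norms}, the norms of $\phi_\lambda-1$, $\phi_\lambda\check\phi_\lambda-1$, and $\chi$ are bounded by an absolute multiple of $\sqrt h$. (For $w=1$ the first two functions vanish.) Since $|\chi|\le1$ and $|\phi_{\lambda_0}|\le2$ on the circle, the bound on $\|B_\theta\|_2$ follows.

A direct computation gives $1-\chi\check\chi=\lambda_0\phi_{\lambda_0}\check\phi_{\lambda_0}$. Therefore, at $\gamma=\ii$ the entries $B_{21}$ and $B_{22}+1$ are equal to $v$ and $v\check v$, respectively, multiplied by bounded functions that do not depend on $w$. Here
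$$
v(z)=(1-z)\phi_\lambda(z)=1-z-\sigma z+\frac{\sigma^2z^2}{1-\lambda z}.
$$
By \eqref{eq_norms}, each of $v$ and $v\check v$ is an affine function of $\sigma$ plus a remainder of norm $O\bigl(|\sigma|^2/\sqrt{1-|\lambda|^2}\bigr)$. The two inequalities in \eqref{eq_disc} give the two bounds in \eqref{eq_smooth}.
\end{proof}

\subsection{One hidden block}\label{S_hidden}

Let $N/2\le N'\le N$ and $\varsigma=T/N'\le2\tau$. Denote by $\mathbb P_0$ the law of $T$ steps of a standard $N'$-dimensional random walk started at zero, and by $\E_0$ the corresponding expectation. For admissible $\theta$, consider the following alternative. Choose a uniformly random $N'\times2$ matrix $U$ with orthonormal columns. Let $U^*X_t$ follow the VAR($1$) with polynomial $a_\theta$, and let $X_t$ be a random walk in the orthogonal directions. The errors are standard Gaussian, and $X_0=0$. Let $\mathcal L_\theta$ be the density of this mixture with respect to $\mathbb P_0$.

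We describe the inner products of the $\mathcal L_\theta$ through an auxiliary map. For a matrix function $B$ with $\|B\|_2<1$, set
$$
\Phi(B)=\bigoplus_{j\ge1}\frac1{\sqrt{2j}}\tr\bigl(B(z_1)\cdots B(z_j)\bigr),\qquad\mathcal F(B)=\bigoplus_{i\ge0}\frac{\Phi(B)^{\otimes i}}{\sqrt{i!}} ,
$$
where the $j$th component of $\Phi(B)$ lies in $L^2$ of the $j$-dimensional torus. The norm of the $j$th trace is at most $\sqrt2\|B\|_2^j$. So $\mathcal F$ is a holomorphic map from the unit ball into a Hilbert space, and
\begin{equation}\label{eq_Fock}
\langle\mathcal F(B),\mathcal F(B')\rangle=\exp\langle\Phi(B),\Phi(B')\rangle,\qquad\|\mathcal F(B)\|^2\le\frac1{1-\|B\|_2^2}.
\end{equation}
We now choose $h$ so that $2\tau C_0^2h\le1/100$, and put $\mathcal G(\theta)=\mathcal F(\sqrt\varsigma B_\theta)$. For all the parameters allowed in Lemma \ref{L_block} we have $\varsigma\|B_\theta\|_2^2\le1/100$ and $\|\mathcal G(\theta)\|^2\le100/99$.

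\begin{lemma}\label{L_second_moment}
For admissible $\theta,\theta'$ the number $\langle\mathcal G(\theta),\mathcal G(\theta')\rangle$ is real, and uniformly in $\theta,\theta'$,
$$
\E_0\mathcal L_\theta\mathcal L_{\theta'}=\langle\mathcal G(\theta),\mathcal G(\theta')\rangle+O(N^{-1/2}).
$$
\end{lemma}

\begin{proof}
Let $I_{2T}+\mathbf B_\theta$ be the covariance matrix of the $T$ increments of the block. It is positive definite and has norm less than $2$ by \eqref{eq_psi_bounds}, so $\|\mathbf B_\theta\|<1$. The $(t,t')$ block of $\mathbf B_\theta$ equals $[z^{t-t'}]B_\theta+O(\rho_0^{t+t'})$. For a real $2\times2$ matrix $Y$, let $\mathbf Y=I_T\otimes Y$. Then
\begin{equation}\label{eq_Toeplitz}
\tr(\mathbf B_\theta\mathbf Y\mathbf B_{\theta'}\mathbf Y^*)=T\oint\tr(B_\theta YB_{\theta'}Y^*)+O(\|Y\|^2).
\end{equation}
In particular, $\|\mathbf B_\theta\|_F^2\le N'/10$ for large $N$.

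Suppose that two centered Gaussian laws have covariance matrices $I+Q$ and $I+Q'$ with $\|Q\|,\|Q'\|<1$. A Gaussian integration shows that the inner product of their densities with respect to the standard Gaussian law is $\det(I-QQ')^{-1/2}$. Hence,
\begin{equation}\label{eq_det}
\E_0\mathcal L_\theta\mathcal L_{\theta'}=\E\det\Bigl(I-\frac1{N'}\mathbf B_\theta\mathbf Y\mathbf B_{\theta'}\mathbf Y^*\Bigr)^{-1/2},
\end{equation}
where $Y=\sqrt{N'}\,U^*U'$ and $U'$ is an independent copy of $U$. The matrix $U^*U'$ is distributed as a $2\times2$ corner of a uniformly random orthogonal matrix. So $Y$ has density proportional to $\det(I-Y^*Y/N')^{(N'-5)/2}$ on $\|Y\|^2<N'$, see \citet[Chapter 7]{Eaton}.

Expand the logarithm of the determinant in \eqref{eq_det} in traces of powers. The $j$th trace is at most $\frac{N'}{10}(\|Y\|^2/N')^j$ in absolute value. Thus, the integrand is at most $(1-\|Y\|^2/N')^{-N'/20}$, and its product with the density of $Y$ is $O(e^{-\|Y\|^2/3})$. The region $\|Y\|>\ln N$ therefore contributes $O(N^{-1})$.

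On the complementary region the density of $Y$ is the standard Gaussian density times $1+O(N^{-1}\ln^4N)$, and the traces with $j\ge2$ contribute $O(N^{-1}\ln^4N)$ to the logarithm. By \eqref{eq_Toeplitz}, up to an error $O(N^{-1/2})$, the expectation \eqref{eq_det} equals
$$
\E\exp\Bigl(\frac\varsigma2\oint\tr(B_\theta YB_{\theta'}Y^*)\Bigr),
$$
where the entries of $Y$ are now i.i.d.\ standard Gaussian.

For admissible parameters, $B_\theta(z)^*=B_\theta(1/z)=\overline{B_\theta(z)}$ on the circle. So the last integral over the circle is the quadratic form in the entries of $Y$ given by the real symmetric $4\times4$ matrix $\mathcal M=\oint B_\theta\otimes\overline{B_{\theta'}}$, and $\varsigma\|\mathcal M\|\le1/100$. The expectation equals
$$
\det(I-\varsigma\mathcal M)^{-1/2}=\exp\Bigl(\sum_{j\ge1}\frac{\varsigma^j}{2j}\tr\mathcal M^j\Bigr)=\exp\bigl\langle\Phi(\sqrt\varsigma B_\theta),\Phi(\sqrt\varsigma B_{\theta'})\bigr\rangle .
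$$
It remains to use \eqref{eq_Fock}.
\end{proof}

The next lemma produces a signed mixture of blocks of rank two that is almost indistinguishable from a signed mixture of blocks of rank one.

\begin{lemma}\label{L_measures}
For large $N$ there are finitely supported real signed measures $\nu_1$ and $\nu_2$ with the following properties. The measure $\nu_i$ is carried by admissible $\theta$ with $r(\theta)=i$, has total mass $1$, and has total variation at most $N^{1/8}$. The functions $\bar{\mathcal L}_i=\int\mathcal L_\theta\,d\nu_i(\theta)$ satisfy
$$
\E_0(\bar{\mathcal L}_2-\bar{\mathcal L}_1)^2\le C(\ln N)^{-3},\qquad\E_0(\bar{\mathcal L}_1-1)^2\le1/64 .
$$
\end{lemma}

\begin{proof}
Let $\ell\ge3$ be an integer. We approximate the vector $\mathcal G(1,\ii)$ in two ways.

\textbf{Step 1.} By \eqref{eq_Fock} and Cauchy's estimates, the first two derivatives of $\mathcal F$ are bounded on the ball of radius $1/10$. Lemma \ref{L_block} gives $\|B_{(w,\ii)}-B_{(1,\ii)}\|_2\le C|1-w|$. Taylor's formula and \eqref{eq_smooth} then provide a vector $\dot{\mathcal G}$ with $\|\dot{\mathcal G}\|\le C$ and
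\begin{equation}\label{eq_G_smooth}
\bigl\|\mathcal G(w,\ii)-\mathcal G(1,\ii)-(1-w)\dot{\mathcal G}\bigr\|\le C\frac{|1-w|^2}{\sqrt{1-|w|}},\qquad|w|<1 .
\end{equation}
Let $J(x)$ be the Jackson kernel, i.e., the probability density on $[-\pi,\pi]$ proportional to $\bigl(\sin(\ell x/2)/\sin(x/2)\bigr)^4$. It is an even trigonometric polynomial of degree less than $2\ell$, and $\int x^2J(x)\,dx\le C\ell^{-2}$ \citep[Chapter 7]{DL}. For a function $u(w)=\sum_ju_jw^j$ holomorphic in the unit disc, define
$$
\mathcal Eu=\int_{-\pi}^\pi\Bigl[2u\bigl((1-\tfrac1\ell)e^{\ii x}\bigr)-u\bigl((1-\tfrac2\ell)e^{\ii x}\bigr)\Bigr]J(x)\,dx=\sum_{j<2\ell}e_ju_j .
$$
Here $|e_j|\le3$, $e_0=1$, and $e_1=\int\cos x\,J(x)\,dx=1+O(\ell^{-2})$. On the two circles of integration, the right-hand side of \eqref{eq_G_smooth} is at most $C\ell^{1/2}(\ell^{-2}+x^2)$. Hence,
\begin{equation}\label{eq_extrapolation}
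\|\mathcal E\mathcal G(\cdot,\ii)-\mathcal G(1,\ii)\|\le C\ell^{-3/2}.
\end{equation}

\textbf{Step 2.} We return to admissible parameters by interpolation. Let $\mathcal Iu$ be the polynomial of degree at most $q=7\ell$ that agrees with $u$ at the nodes $j/(8q)$, $0\le j\le q$. Suppose that a vector-valued function $u$ is holomorphic and has norm at most $1$ in $|x|<R'$. Hermite's remainder formula gives
\begin{equation}\label{eq_Hermite}
\sup_{|x|\le R}\|u(x)-\mathcal Iu(x)\|\le\frac{R'}{R'-R}\Bigl(\frac{R+1/8}{R'-1/8}\Bigr)^{q+1}\le2^{-q}
\end{equation}
for both $(R,R')=(1,4)$ and $(R,R')=(\frac18,1)$. For $|x|\le1$, the absolute values of the Lagrange basis polynomials sum to at most $\sum_j(9q)^q/(j!(q-j)!)\le(18e)^q$.

Define a complex measure $\nu'$ on the nodes by $\int u\,d\nu'=\mathcal Iu(\ii)$, and a measure $\nu''$ by $\int u\,d\nu''=\mathcal E\mathcal Iu$. Both have mass $1$ and total variation at most $C^\ell$. Put $\tilde{\mathcal G}(w)=\int\mathcal G(w,\gamma)\,d\nu'(\gamma)$. The first case of \eqref{eq_Hermite} shows that
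\begin{equation}\label{eq_gamma}
\|\tilde{\mathcal G}(w)-\mathcal G(w,\ii)\|\le C2^{-q}\qquad\text{for }|w|<1\text{ and for }w=1 .
\end{equation}
By the second case and Cauchy's estimates, the $j$th Taylor coefficients of $\tilde{\mathcal G}$ and $\mathcal I\tilde{\mathcal G}$ differ by at most $C8^j2^{-q}$. So $\|\int\tilde{\mathcal G}\,d\nu''-\mathcal E\tilde{\mathcal G}\|\le C2^{-\ell}$. Combining this with \eqref{eq_extrapolation} and \eqref{eq_gamma}, we see that the measures $\nu_2=\nu''\otimes\nu'$ and $\nu_1=\delta_1\otimes\nu'$ satisfy
\begin{equation}\label{eq_two_measures}
\Bigl\|\int\mathcal G\,d(\nu_2-\nu_1)\Bigr\|\le C\ell^{-3/2},\qquad\Bigl\|\int\mathcal G\,d\nu_1\Bigr\|^2\le\frac{100}{99}+C2^{-q}.
\end{equation}

\textbf{Step 3.} The inner products of the vectors $\mathcal G(\theta)$ with admissible $\theta$ are real. Therefore, replacing $\nu_1$ and $\nu_2$ by their real parts does not increase the norms in \eqref{eq_two_measures}, and it preserves the masses. Choose $\ell=\lfloor c\ln N\rfloor$ with $c$ so small that the total variations are at most $N^{1/8}$. By Lemma \ref{L_second_moment}, replacing $\mathcal G(\theta)$ with $\mathcal L_\theta$ changes the squared norms in \eqref{eq_two_measures} by $O(N^{-1/4})$. Finally, $\E_0\bar{\mathcal L}_1=1$, so that $\E_0(\bar{\mathcal L}_1-1)^2\le1/99+o(1)$.
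\end{proof}

\subsection{Many hidden blocks}\label{S_hybrid}

The measures of Lemma \ref{L_measures} are not priors, and normalizing them shrinks the difference in ranks by a factor of up to $N^{1/8}$. We compensate by using order $N$ blocks and changing them one at a time.

\begin{proof}[Proof of Theorem \ref{Th_lower}]
Set $M=\lfloor N/4\rfloor$ and $N'=N-2(M-1)$. For admissible $\theta_1,\dots,\theta_M$ and an orthogonal matrix $O$, consider the VAR($1$) with $\Lambda=I$, $\mu=0$, zero initial values, and
$$
A(z)=O\,\diag\bigl(a_{\theta_1}(z),\dots,a_{\theta_M}(z),(1-z)I_{N-2M}\bigr)\,O^* .
$$
Its rank is $r=\sum_ir(\theta_i)$. By \eqref{eq_psi_bounds}, it belongs to $\mathcal P(K,\rho)$. The same is true if one of the blocks is replaced by $(1-z)I_2$.

Let $D=c(\ln N)^{3/2}$ with a small $c>0$. Suppose that an estimator $\tilde r$ satisfies $\Prob(|\tilde r-r|\le D)\ge1/2$ in all these models. We will reach a contradiction.

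The measure $\nu_2-\nu_1$ has mass zero. So $\nu_2-\nu_1=\varrho\,(\pi_+-\pi_-)$, where $\pi_\pm$ are probability measures on admissible parameters and $1\le\varrho\le N^{1/8}$. For $0\le j\le M$, consider the prior under which $O$ is uniformly distributed, $\theta_1,\dots,\theta_j$ have law $\pi_+$, the remaining $\theta_i$ have law $\pi_-$, and all of them are independent. Let $[x]_D$ denote the point of $[-D-2,D+2]$ closest to $x$. Let $\alpha_j$ be the expectation of $[\tilde r-r]_D$ under the $j$th prior.

To compare $\alpha_j$ with $\alpha_{j-1}$, condition on the parameters $\theta_i$, $i\ne j$, and on the corresponding $2(M-1)$ columns of $O$. Their joint law is the same under the two priors. The coordinates of $X_t$ along these columns are independent of the other coordinates, and their law does not depend on $\theta_j$. In the orthogonal complement, which has dimension $N'$, we see exactly the mixture of Section \ref{S_hidden}.

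Let $\mathbb P_0$ now denote the law of all the data when the $j$th block is replaced by $(1-z)I_2$. This model has rank $r'=\sum_{i\ne j}r(\theta_i)$. Given also $\theta_j$, the density of the data with respect to $\mathbb P_0$ is $\mathcal L_{\theta_j}$. With $x=\tilde r-r'$, it follows that $\varrho\,(\alpha_j-\alpha_{j-1})$ is the average over the conditioning variables of
\begin{equation}\label{eq_increment}
\E_0\bigl([x-2]_D\,\bar{\mathcal L}_2-[x-1]_D\,\bar{\mathcal L}_1\bigr)=\E_0\bigl([x-2]_D(\bar{\mathcal L}_2-\bar{\mathcal L}_1)\bigr)-\E_0\upsilon-\E_0\bigl(\upsilon(\bar{\mathcal L}_1-1)\bigr),
\end{equation}
where $\upsilon=[x-1]_D-[x-2]_D$.

We have $0\le\upsilon\le1$, and $\upsilon=1$ when $|x|\le D$. Our assumption on $\tilde r$, applied to $\mathbb P_0$, gives $\E_0\upsilon\ge1/2$. By Lemma \ref{L_measures} and the Cauchy--Schwarz inequality, \eqref{eq_increment} is at most
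$$
C(D+2)(\ln N)^{-3/2}-\frac12+\frac18\le-\frac14
$$
if $c$ is small and $N$ is large. Summing over $j$, we get
$$
2(D+2)\ge\alpha_0-\alpha_M\ge\frac M{4\varrho}\ge\frac{N^{7/8}}{20},
$$
which is false for large $N$.
\end{proof}

\end{document}
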